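# The volume-order large deviation rate in first- and last-passage percolation exists for every weight law

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a class of regular tails, Cranston, Gauthier and Mountford determined when an abnormally large passage time has probability exp(−Θ(n^d)). We prove that in both of their models the rate at speed n^d exists for every weight law. The rate is convex, and it equals a capacity built from a convex surface tension. Their series test decides its positivity, with no regularity assumption. For the laws in their class for which the series diverges, we find the exact leading-order asymptotics.

## 1. Introduction

### 1.1 The models

Fix $d\ge2$ and put $q=d/(d-1)$. Each model has a lattice $\mathbb L$, a set of steps $S$, and i.i.d. weights $\tau_e$, distributed as $\tau$, on the edges $(z,z+s)$ with $s\in S$. Let $T(z,z')$ be the infimum of the weights of paths from $z$ to $z'$.

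**(U) Undirected model.** Here $\mathbb L=\mathbb Z^d$ and $S=\{\pm e_i\}$. The two orientations of an edge share a weight $\tau\ge0$, and we exclude $\tau\equiv0$. Fix $x\in\mathbb R^d\setminus\{0\}$ and let $T_n=T(0,\lfloor nx\rfloor)$.

**(D) Directed model.** Here $\mathbb L=\{z\in\mathbb Z^d:\sum z_i\text{ is even}\}$, $S=\{e_d\pm e_i:i<d\}$, and $\tau$ is real. Let $T_n=\min\{T(0,z):z_d=n\}$.

Model (U) with $x=e_1$ is Model 2 of [CGM]. Model (D) is their Model 1 in $d-1$ space dimensions, with $\tau_e=-X_e$ and $T_n=-Z_n$.

Logarithms are natural. Write
$$h(t)=-\log P(\tau\ge t),\qquad \Lambda(\lambda)=\log Ee^{\lambda\tau^+},\qquad b=\operatorname{ess\,sup}\tau\le\infty .$$
Let $\zeta_*=b|x|_1$ in (U) and $\zeta_*=b$ in (D). For $\zeta>\zeta_*$, the event $\{T_n\ge\zeta n\}$ has probability zero for large $n$.

If $E\tau^+<\infty$, subadditivity gives $T_n/n\to\mu:=\lim ET_n/n$ in probability. In (D), $\mu=\inf_nET_n/n$, which may be $-\infty$.

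The relevant tail condition is
$$\sum_{k\ge0:\ h(2^k)>0}\Big(\frac{2^{kd}}{h(2^k)}\Big)^{1/(d-1)}<\infty. \tag{C}$$

### 1.2 Previous results

* Kesten [K] proved that $-\log P(T_n\ge\zeta n)$ has order $n^d$ in (U) for bounded weights and $\mu<\zeta<\zeta_*$. Chow and Zhang [CZ] proved that the rate exists for face-to-face passage times.
* Cranston, Gauthier and Mountford [CGM, Theorems 1.1 and 1.3] assume $-\log P(\tau>t)=t^df(t)$ for large $t$, with $f$ increasing, and they assume exponential moments. They show that the order is $n^d$ exactly when $\sum_kf(2^k)^{-1/(d-1)}<\infty$, which is equivalent to (C). Their Theorem 1.2 gives the order $n^2/\log n$ for Gaussian weights in (D) with $d=2$.
* Ben-Ari [B] found the order, up to constants, for directed site models when $f$ is continuous and nondecreasing, and for many nonincreasing $f$.
* Basu, Ganguly and Sly [BGS] proved that $\lim n^{-2}\log P(T_n\ge\zeta n)$ exists in (U), $d=2$, for bounded weights with a continuous density. They note that their method extends to higher dimensions and to bounded last-passage models.
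* Verges [V] proved existence of the limit in (U) for all $d$ and all **bounded** weights with $P(\tau=0)<p_c$. The last restriction is not needed for paths confined to a box. His rate is a minimum over metrics, and he shows that it is continuous and nondecreasing.
* Cosco and Nakajima [CN], together with [CNS], found exact asymptotics in (U) for Weibull tails $e^{-\alpha t^r}$ with $r\le d$. For $r=d$ they require $h(t)/t^d$ to converge. For $r>d$ they state that the limit at speed $n^d$ is expected to exist, and leave this open. The same expectation appears in [BGS].

### 1.3 New results

Call a function $v$ on $V\subset\mathbb L$ **admissible** if
$$v(z+s)-v(z)\le\tau_{(z,z+s)}\quad\text{whenever } s\in S\text{ and } z,z+s\in V .$$
For real $m\ge 1$ let $Q_m=\mathbb L\cap[0,m]^d$. Let $A_m(p,\varepsilon)$ be the event that some admissible $v$ on $Q_m$ satisfies $|v(z)-p\cdot z|\le\varepsilon m$ for all $z\in Q_m$. Define the **surface tension**
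$$\sigma(p)=\sup_{\varepsilon>0}\ \liminf_{m\to\infty}\,-m^{-d}\log P(A_m(p,\varepsilon)),\qquad p\in\mathbb R^d .$$

In (U), let $K=\mathbb R^d$ and $Y=\{x\}$. In (D), let $K=\{y:\sum_{i<d}|y_i|\le y_d\le1\}$ and $Y=K\cap\{y_d=1\}$. Define
$$I(\zeta)=\inf\Big\{\int_K\sigma(\nabla u):\ u\text{ Lipschitz on $K$ with compact support},\ \min_Yu-u(0)\ge\zeta\Big\}.$$

**Theorem 1.** *In both models, for every weight law and every $\zeta<\zeta_*$,*
$$\lim_{n\to\infty}-n^{-d}\log P(T_n\ge\zeta n)=I(\zeta).$$
*The function $\sigma$ is convex. On $(-\infty,\zeta_*)$ the function $I$ is finite and convex, hence continuous. Moreover:*

1. *If (C) fails, then $I\equiv0$.*
2. *If (C) holds, then $E\tau^+<\infty$, and $I(\zeta)>0$ if and only if $\zeta>\mu$.*

Theorem 1 removes the regularity and moment hypotheses from the criterion of [CGM], and replaces bounds on the order by a limit. It removes boundedness and the restriction on the atom at zero from the existence results of [BGS, V]. It also proves the statement expected in [CN]. To my knowledge, the convexity of the point-to-point rate and the formula for $I$ are new even for bounded weights.

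The second theorem treats the rest of the class of [CGM]. Let $\mathcal C$ be the convex cone generated by $S$. For $y\in\mathcal C$ put
$$N(y)=\min\Big\{|a|_q:\ a\in[0,\infty)^S,\ \sum_sa_ss=y\Big\},\qquad B=\{y\in\mathcal C:N(y)\le1\}. \tag{1}$$
Let $\varrho$ be the density of $\mathbb L$ and $\nu$ the number of fixed endpoints. Thus $(\varrho,\nu)=(1,2)$ in (U) and $(\varrho,\nu)=(\frac12,1)$ in (D). Put $\kappa=d\varrho|B|$, where $|B|$ is the volume of $B$.

**Theorem 2.** *Suppose that $h(t)\sim t^df(t)$ with $f:[1,\infty)\to(0,\infty)$ nondecreasing, that $\mu>-\infty$, and that*
$$G(n):=\int_1^n\frac{dt}{t\,f(t)^{1/(d-1)}}\to\infty .$$
*Then in both models, for every $\xi>0$,*
$$-\log P\big(T_n\ge(\mu+\xi)n\big)\sim\nu^{1-d}\kappa\,\xi^d\,\frac{n^d}{G(n)^{d-1}} .$$

The case of bounded $f$ in (U) is due to [CN, CNS]. The authors of [CN] remark that their methods also apply to last-passage models.

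Together, Theorems 1 and 2 give the leading-order asymptotics for every law covered by the three theorems of [CGM]. For standard Gaussian weights in (D) with $d=2$, we have $\kappa=\pi/2$ and $G(n)=2\log n$. So their Theorem 1.2 sharpens to
$$-\log P\big(T_n\ge(\mu+\xi)n\big)\sim\frac\pi4\,\xi^2\frac{n^2}{\log n}.$$

### 1.4 Method and conventions

We study one admissible function instead of the whole random metric. This makes the limiting problem convex and removes the need for a Lipschitz bound on the metric.

Several ingredients come from earlier work. The duality between paths and potentials is used in [CN]. Averaging over families of paths is from [CGM, B], and the use of many parallel channels is from [K, CZ]. Tiles separated by slow corridors appear in [BGS, V]. Surface tensions are standard for random surfaces [S], and Section 4 uses the blow-up method [FM].

The constants $C,c$ do not depend on $n$ or $m$. The symbols $\mathbf P,\mathbf E$ refer to auxiliary randomness that is independent of the weights. A *lattice cube of side $m$* is a translate of $Q_m$ by a vector of $2\mathbb Z^d$. Every real cube of side $m+2$ contains one. We write $U_R=\{|y|<R\}$, and $|e|$ for the distance from $0$ to the nearer endpoint of the edge $e$.

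Two facts are used repeatedly. The weight of a path is at least the increment of an admissible function along it. Also, events asserting that an admissible function exists are increasing, so Harris' inequality applies to them.

## 2. The surface tension and the lower bound on the probability

**Lemma 3.**

(a) *$\sigma$ is lower semicontinuous, and $\sigma(p)\le C\,h(\max_sp\cdot s)$.*

(b) *If $p'\cdot s\le0$ for all $s$, then $\sigma(p+p')\le\sigma(p)$. In (U), $\sigma(0)=0$, $\sigma(\theta p)\le\sigma(p)$ for $\theta\in[0,1]$, and $\sigma$ is invariant under permutations and sign changes of the coordinates.*

(c) *If $p\cdot s>b$ for some $s$, then $\sigma(p)=\infty$. In (U), $\sigma(p)\ge\lambda|p|_\infty-\Lambda(\lambda)$ for all $\lambda\ge0$.*

*Proof.* (a) Use $A_m(p',\varepsilon)\subset A_m(p,\varepsilon+|p-p'|_1)$. For the bound, note that $z\mapsto p\cdot z$ is admissible if all weights in $Q_m$ are at least $\max_sp\cdot s$.

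(b) If $v$ is admissible, then so is $v(z)+p'\cdot z$, and in (U) so is $\theta v$. The invariance comes from the symmetries of the cube.

(c) Sum the admissibility inequalities along the $O(m^{d-1})$ lines in direction $s$. On $A_m(p,\varepsilon)$, the average weight of the $s$-edges in $Q_m$ is then at least $p\cdot s-C\varepsilon$. This gives the first claim, and Chernoff's bound gives the second. ∎

**Lemma 4 (gluing).** *Let $w:V\to\mathbb R$ satisfy $w(z+s)-w(z)\le\beta$ on all edges in $V$, and let $\alpha>0$. Let $Q^i\subset V$ be disjoint lattice cubes, and let $v_i$ be admissible on $Q^i$ with $|v_i-w|\le a_i$. For $z\in Q^i$ put*
$$\rho(z)=\alpha\big(\operatorname{dist}_\infty(z,\mathbb L\setminus Q^i)-1\big),$$
*and call $\{z\in Q^i:\rho(z)\ge a_i\}$ the core of $Q^i$. Suppose $\tau_e\ge\beta+\alpha$ for every edge in $V$ that is not contained in a core.*

*Then some admissible $v$ on $V$ satisfies $|v-w|\le\max_ia_i$, and $v=w$ at all vertices adjacent to $\mathbb L\setminus V$.*

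*Proof.* Put $v=\operatorname{median}(w-\rho,\,v_i,\,w+\rho)$ on $Q^i$, and $v=w$ off the cubes. All steps have $|s|_\infty=1$. Hence, if an edge is not contained in one cube, then $v=w$ at its endpoints in $V$.

In a core, $v=v_i$. On any other edge of $Q^i$, the increment of the median is at most the largest of the three increments. This is at most $\max(\tau_e,\beta+\alpha)=\tau_e$. ∎

**Proposition 5.** *Let $E$ be a compact convex set with nonempty interior. Let $u$ be Lipschitz on $E$, with $s\cdot\nabla u\le\beta<b$ a.e. for all $s$. Put $w_n(z)=nu(z/n)$. Let $\mathcal A_n(u,\varepsilon)$ be the event that some admissible $v$ on $\mathbb L\cap nE$ satisfies $|v-w_n|\le\varepsilon n$, with $v=w_n$ at the vertices adjacent to the complement. Then for all $\varepsilon>0$,*
$$\limsup_{n\to\infty}-n^{-d}\log P(\mathcal A_n(u,\varepsilon))\le\int_E\sigma(\nabla u).$$

*Proof.* Here $n$ may be real. Fix $\alpha>0$ with $\beta+\alpha<b$, so that $h(\beta+\alpha)<\infty$.

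*Step 1.* We show that if $\max_sp\cdot s\le\beta$, then for every $\varepsilon>0$,
$$\limsup_{n\to\infty}-n^{-d}\log P(A_n(p,\varepsilon))\le\sigma(p). \tag{2}$$
Given $\eta\in(0,1)$, choose $m\ge1/\eta$ with $P(A_m(p,\eta))\ge e^{-(\sigma(p)+\eta)m^d}$. Place $\lfloor n/(m+3)\rfloor^d$ disjoint lattice cubes of side $m$ in $Q_n$, and require the translate of $A_m(p,\eta)$ in each.

After adding constants to the resulting functions, we apply Lemma 4 with $w(z)=p\cdot z$ and $a_i=\eta m$. For large $n$, at most $C\eta n^d$ edges are not in a core, where $C$ does not depend on $\eta$. By Harris' inequality,
$$-n^{-d}\log P(A_n(p,\varepsilon))\le\sigma(p)+\eta+C\eta\,h(\beta+\alpha).$$
Letting $\eta\to0$ gives (2).

*Step 2.* The function $\sigma(\nabla u)$ is bounded, by Lemma 3(a). Almost every point is a Lebesgue point of it and a point of differentiability of $u$. By Vitali's theorem, there are finitely many disjoint closed cubes $W_i\subset E$, with centres $y_i$, sides $r_i\le1$ and slopes $p_i=\nabla u(y_i)$ satisfying $\max_s p_i\cdot s\le\beta$, such that:

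* $|u(y)-u(y_i)-p_i\cdot(y-y_i)|\le\eta r_i$ on $W_i$;
* $\sum_i\sigma(p_i)r_i^d\le\int_E\sigma(\nabla u)+\eta$;
* $|E\setminus\bigcup_iW_i|\le\eta$.

In each $nW_i$ take a lattice cube of side $nr_i-2$, and require the translate of $A_{nr_i-2}(p_i,\eta)$ there. Since $E$ is convex, the increments of $w_n$ along edges are at most $\beta$. Apply Lemma 4 with $w=w_n$ and $a_i=2\eta nr_i$. Again at most $C\eta n^d$ edges are not in a core.

For $2\eta\le\varepsilon$, (2) and Harris' inequality bound the limsup by $\int_E\sigma(\nabla u)+\eta+C\eta h(\beta+\alpha)$. Let $\eta\to0$. ∎

For $\theta\in(0,1)$, define $u^\theta=(1-\theta)u$ in (U) and $u^\theta(y)=u(y)-\theta y_d$ in (D). On gradients this is an affine map $p\mapsto p^\theta$, and $\sigma(p^\theta)\le\sigma(p)$ by Lemma 3(b). It maps each bounded subset of $\{\max_sp\cdot s\le b\}$ into $\{\max_sp\cdot s\le\beta\}$ for some $\beta<b$.

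**Corollary 6.** *The function $\sigma$ is convex, and $I$ is finite and convex on $(-\infty,\zeta_*)$.*

*Proof.* Let $r=tp+(1-t)p'$, with $0<t<1$ and $p\ne p'$. Suppose first that $p\cdot s<b$ and $p'\cdot s<b$ for all $s$. Let $\chi$ be a continuous 1-periodic function with slope $1-t$ on $(0,t)$ and slope $-t$ on $(t,1)$. On $[0,1]^d$, the functions
$$u_k(y)=r\cdot y+k^{-1}\chi\big(k(p-p')\cdot y\big)$$
converge uniformly to $r\cdot y$. Their gradients equal $p$ and $p'$ on sets whose volumes tend to $t$ and $1-t$. Proposition 5 gives $\sigma(r)\le t\sigma(p)+(1-t)\sigma(p')$.

For general $p,p'$ with finite $\sigma$, Lemma 3(c) lets us apply this to $p^\theta$ and $p'^\theta$. Then let $\theta\to0$ and use lower semicontinuity.

Convexity of $I$ follows by taking convex combinations of test functions. For finiteness, use $u=\zeta y_d$ in (D). In (U), use $u=-\zeta^+(1-|y|_1/|x|_1)^+$. ∎

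**Corollary 7.** *For every law and every $\zeta<\zeta_*$, $\ \limsup_n-n^{-d}\log P(T_n\ge\zeta n)\le I(\zeta)$.*

*Proof.* Let $\zeta<\zeta'<\zeta_*$, and let $u$ be a test function for $I(\zeta')$ with finite integral. By Lemma 3(c), Proposition 5 applies to $u^\theta$.

In (D), take $E=K$. All paths from $0$ to level $n$ stay in $nK$. In (U), let $E$ be a cube whose interior contains $0$, $x$ and the support of $u$. The admissible function then extends by zero to all of $\mathbb Z^d$.

In both cases, $\mathcal A_n(u^\theta,\varepsilon)\subset\{T_n\ge\zeta n\}$ for small $\theta,\varepsilon$ and large $n$. So the limsup is at most $I(\zeta')$. Let $\zeta'\downarrow\zeta$. ∎

**Proof of Theorem 1 when (C) fails.** By Corollary 7, it suffices to show that $I(\zeta)=0$ for $\zeta>0$.

Let $c_k$ be the terms of the divergent series (C). All $h(2^k)$ are finite. Fix $L>0$, take a finite set $\mathcal J$ of indices, and put $\theta=L/\sum_{\mathcal J}c_k$. We can make $\theta$ arbitrarily small. Set
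$$r_k=2^{1-k}\theta c_k,\qquad w(y)=-\sum_{k\in\mathcal J}2^{k-1}(r_k-|y|_\infty)^+ .$$
Then $w(0)=-L$. At a.e. $y$ in the support of $w$ we have $s\cdot\nabla w\le2^k$, where $k$ is the largest index with $r_k>|y|_\infty$. By Lemma 3(a),
$$\int_{\operatorname{supp}w}\sigma(\nabla w)\le C\sum_{\mathcal J}r_k^dh(2^k)=C\,2^d\theta^{d-1}L .$$
The right side tends to $0$ with $\theta$. Since the $h(2^k)$ are bounded below, this also gives $\max r_k\to0$.

In (U), take $L=\zeta$ and $u=w$. In (D), take $M>0$, $L=\zeta+M$ and $u=w-My_d$. Lemma 3(a,b) then gives $I(\zeta)\le Ch(-M)$, which tends to $0$ as $M\to\infty$. ∎

## 3. Random paths

Let $h^*(\lambda)=\sup_{t\ge0}(\lambda t-h(t))^+$.

**Lemma 8.** *For $0<\theta<1$ and $\lambda\ge0$,*
$$\Lambda(\lambda)\le\theta h^*(\lambda/\theta)-\log(1-\theta). \tag{3}$$
*Under (C), $\Lambda(\lambda)\le C\lambda^q$ for $\lambda\ge1$, and $\int_0^1\Lambda(\lambda r^{1-d})r^{d-1}dr<\infty$ for every $\lambda>0$.*

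*Proof.* We have $P(h(\tau)\ge t)\le e^{-t}$, so $Ee^{\theta h(\tau)}\le1/(1-\theta)$. Also $\lambda\tau^+\le\theta h^*(\lambda/\theta)+\theta h(\tau)$. These two facts give (3).

If $h(2^{k_0})>0$, monotonicity of $h$ gives
$$h^*(\lambda)\le\lambda\Big(2^{k_0}+\sum_{k\ge k_0}2^{k+1}\mathbf 1\{h(2^k)<\lambda2^{k+1}\}\Big).$$
Integrate this against $\lambda^{-1-q}d\lambda$ over $[1,\infty)$. The $k$th term contributes at most a constant times the $k$th term of (C). So (C) implies $\int_1^\infty\Lambda(\lambda)\lambda^{-1-q}d\lambda<\infty$. The two claims follow, by monotonicity of $\Lambda$ and by a change of variables respectively. ∎

The function $N$ in (1) is convex, 1-homogeneous and comparable to $|y|$ on $\mathcal C$. The set $B$ is compact and convex, with nonempty interior. The minimizer $a(y)$ in (1) is unique, 1-homogeneous, and continuous in the interior of $\mathcal C$. In (U), $a_{\pm e_i}(y)=y_i^\pm$.

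For $y\in\mathcal C$, define a path $\gamma_y$ from $0$ as follows. It makes the step $s$ at each time $t\in(0,1]$ at which $ta_s(y)$ is a positive integer, with ties broken in a fixed order. This path is self-avoiding and has at most $C|y|$ steps. At time $t$ it is within distance $C$ of $ty$. Call its endpoint $\hat y$.

Let $y$ be uniform in $mB$, where $m\ge1$. The direction of $y$ has a bounded density on the sphere. So for $L\ge1$,
$$\mathbf P(\hat y=z)\le Cm^{-d},\qquad \mathbf P\big(\operatorname{dist}(z,[0,y])\le L\big)\le C\Big(\frac L{1+|z|}\Big)^{d-1}. \tag{4}$$

Let $F_m^+(z)=\mathbf E\sum_{e\in z+\gamma_y}\tau_e^+$. Define $F^-_m(z)$ in the same way, using the path $z-\gamma_y$ traversed from $z-\hat y$ to $z$. If $v$ is admissible within distance $Cm$ of $z$, then
$$\mathbf Ev(z+\hat y)-F_m^+(z)\le v(z)\le\mathbf Ev(z-\hat y)+F_m^-(z). \tag{5}$$

**Lemma 9.** *Assume (C), and let $\varepsilon,H>0$. For every sufficiently small $\delta>0$, we have $P(F^\pm_{\delta n}(z)>\varepsilon n)\le e^{-Hn^d}$ for all large $n$.*

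*Proof.* Take $z=0$. There are at most $Ck^{d-1}$ edges with $k-1\le|e|<k$. By (4), each has coefficient at most $Ck^{1-d}$ in $F^\pm_{\delta n}(0)$, and the coefficient is zero if $k>C\delta n$. Hence
$$\log Ee^{\lambda n^{d-1}F^\pm_{\delta n}(0)}\le C\sum_{k\le C\delta n}k^{d-1}\Lambda\big(C\lambda(n/k)^{d-1}\big)\le Cn^d\int_0^{C\delta}\Lambda(C\lambda r^{1-d})r^{d-1}dr .$$
Take $\lambda=(H+1)/\varepsilon$. By Lemma 8, the right side is at most $n^d$ for small $\delta$. Apply Markov's inequality. ∎

This lemma lets us replace uniform closeness by closeness in mean in the definition of $\sigma$. Let $\hat A_m(p,\varepsilon)$ be the event that some admissible $v$ on $Q_m$ satisfies $\sum_{z\in Q_m}|v(z)-p\cdot z|\le\varepsilon m^{d+1}$.

**Lemma 10.** *Assume (C). If $c<\sigma(p)$, there is $\varepsilon>0$ such that $P(\hat A_m(p,\varepsilon))\le e^{-cm^d}$ for all large $m$.*

*Proof.* We may assume $c\ge0$. Choose $c'\in(c,\sigma(p))$, and then $\eta>0$ with $P(A_m(p,\eta))\le e^{-c'm^d}$ for all large $m$.

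Let $\delta$ be small. By Lemma 9 and a union bound, $F^\pm_{\delta m}\le\eta m/4$ throughout $Q_m$, outside an event of probability $e^{-c'm^d}$. If this holds and $v$ realizes $\hat A_m(p,\varepsilon)$, then (4) and (5) give
$$|v(z)-p\cdot z|\le\big(\eta/4+C|p|\delta+C\varepsilon\delta^{-d}\big)m$$
on a fixed lattice subcube of side $m'\ge(1-C\delta)m$.

Choose first $\delta$ and then $\varepsilon$ so that the right side is at most $\eta m'$ and $c'(1-C\delta)^d>c$. Then $P(\hat A_m(p,\varepsilon))\le e^{-c'm^d}+P(A_{m'}(p,\eta))\le e^{-cm^d}$ for large $m$. ∎

## 4. The upper bound on the probability

Throughout this section we assume (C). We use two standard facts about functions of bounded variation on a ball $U$ [AFP, Theorems 3.23 and 3.83].

* The set $\{u:|u|\le C,\ |Du|(U)\le C\}$ is compact in $L^1(U)$.
* Let $\nabla u$ denote the density of the absolutely continuous part of $Du$. For a.e. $y$, the cubes $W(y,r)$ with centre $y$ and side $r$ satisfy
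$$\int_{W(y,r)}|u(y')-u(y)-\nabla u(y)\cdot(y'-y)|\,dy'=o(r^{d+1})\quad\text{as }r\to0. \tag{6}$$

Fix $\zeta<\zeta_*$. In (U) we may assume $\zeta>0$, since otherwise $I(\zeta)=0$. Put
$$J=\liminf_n-n^{-d}\log P(T_n\ge\zeta n).$$
This is finite by Corollary 7.

**Proposition 11.** *For every $\eta\in(0,1)$ and every large $R$, there is a Lipschitz function $\bar u$ on $U_R$ with*
$$\min_Y\bar u-\bar u(0)\ge\zeta-2\eta,\qquad\int_{U_R}\sigma(\nabla\bar u)\le J+\eta .$$

*Proof.* Restrict $n$ to a subsequence along which $J$ is a limit. Let $U=U_{R+1}$ and $V_n=\mathbb L\cap nU_{R+2}$.

*Step 1: an admissible function.* Let $\Gamma_n$ be the event that all weights in $V_n$ are at least $-M$. In (U), take $M=0$. In (D), take $M>|\zeta|$ so large that $P(\Gamma_n)\ge e^{-\eta n^d}$.

On $\Gamma_n\cap\{T_n\ge\zeta n\}$, let $\tilde T(z)$ be the passage time from $0$ to $z$ inside $V_n$ for the nonnegative weights $\tau_e+M$. It is $+\infty$ if there is no such path. Put
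$$v_n(z)=\min\{\tilde T(z),(\zeta+M)n\}-Mz_d .$$
This function is admissible on $V_n$, with $v_n(0)=0$ and $|v_n|\le Cn$. In (U), $v_n(\lfloor nx\rfloor)=\zeta n$. In (D), $v_n(z)=(\zeta+M)n-Mz_d$ whenever $z_d\ge n$.

Choose $\delta$ so small that $\delta B\subset U_{\eta/(M+1)}$ and Lemma 9 applies with $\varepsilon=\eta$ and $H=J+2$.

Since $\Lambda$ is finite everywhere, $Ee^{\lambda(\tau-L)^+}\to1$ as $L\to\infty$, for each $\lambda$. By Chernoff's bound, we can therefore choose constants $L_j$, $j\ge1$, such that for all $n$,
$$\sum_{e\subset V_n}(\tau_e-L_j)^+\le n^d/j \tag{7}$$
fails with probability at most $e^{-(J+1+j)n^d}$.

Let $E_n$ be the event that all of the following hold:

* $\Gamma_n$ occurs and $T_n\ge\zeta n$;
* (7) holds for every $j$;
* $F^+_{\delta n}(0)\le\eta n$, and in (U) also $F^+_{\delta n}(\lfloor nx\rfloor)\le\eta n$.

Harris' inequality for the first item and a union bound for the others give
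$$\limsup_n-n^{-d}\log P(E_n)\le J+\eta. \tag{8}$$

*Step 2: compactness.* On $E_n$, let $u_n(y)=v_n([ny])/n$, where $[\,\cdot\,]$ denotes the nearest point of $\mathbb L$.

For each $s$, the increments of $v_n$ along the $s$-edges have sum $O(n^d)$, by telescoping. Their positive parts have sum $O(n^d)$, by (7). So their absolute values also have sum $O(n^d)$. Since $S$ generates the group $\mathbb L$, we get $|Du_n|(U)\le C$. Thus $u_n$ lies in a fixed compact subset of $L^1(U)$, consisting of bounded BV functions.

This set contains a function $u$ such that, for every $\varepsilon>0$,
$$\liminf_n-n^{-d}\log P\big(E_n\cap\{\|u_n-u\|_{L^1(U)}<\varepsilon\}\big)\le J+\eta. \tag{9}$$
Otherwise, a cover by finitely many balls would contradict (8). In particular, $u$ is the $L^1$ limit of $u_n$ along some sequence of configurations in the events $E_n$, with $n\to\infty$.

*Step 3: we show that $\int_U\sigma(\nabla u)\le J+\eta$.* Fix $H,\theta>0$ and let $\varphi=\min(\sigma(\nabla u),H)$. For a.e. $y$, Lemma 10 with $p=\nabla u(y)$ and $c=\varphi(y)-\theta$ provides a number $\varepsilon(y)>0$.

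Let $c_1$ be a small constant depending only on $d$. By (6), Lebesgue's differentiation theorem and Vitali's theorem, there are finitely many disjoint closed cubes $W_i=W(y_i,r_i)\subset U$ such that:

* the integral in (6) over $W_i$ is at most $c_1\varepsilon(y_i)r_i^{d+1}$;
* $\sum_i\varphi(y_i)r_i^d\ge\int_U\varphi-\theta$.

Suppose that $n$ is large and $\|u_n-u\|_{L^1(U)}<c_1\min_i\varepsilon(y_i)r_i^{d+1}$. Then, in a fixed lattice cube inside each $nW_i$, the function $v_n$ plus a constant realizes the translate of $\hat A_{nr_i-2}(\nabla u(y_i),\varepsilon(y_i))$. These events are independent. Lemma 10 and (9) give
$$J+\eta\ge\sum_i(\varphi(y_i)-\theta)r_i^d\ge\int_U\varphi-\theta-\theta|U| .$$
Let $\theta\to0$ and then $H\to\infty$.

*Step 4: smoothing.* By (7), the difference quotient $n(u_n(y+s/n)-u_n(y))$ is at most $L_j$ plus a nonnegative function with integral at most $C/j$. In the limit, $s\cdot Du$ is at most $L_j\,dy$ plus a positive measure of mass at most $C/j$. As $j$ is arbitrary, the singular part of $s\cdot Du$ is nonpositive, for every $s\in S$.

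For $y\in U_R$, let $\bar u(y)$ be the average of $u$ over $y+\delta B$. Since $u$ is bounded and $B$ is convex, $\bar u$ is Lipschitz. At a.e. $y$, its gradient is the average of $\nabla u$ over $y+\delta B$, plus a vector $p'$ with $p'\cdot s\le0$ for all $s$. Lemma 3(b), Jensen's inequality and Step 3 give
$$\int_{U_R}\sigma(\nabla\bar u)\le\int_U\sigma(\nabla u)\le J+\eta .$$

*Step 5: boundary values.* Let $y$ be uniform in $\delta nB$, and let $z_n\in\mathbb L$ satisfy $z_n/n\to y_0\in U_R$. Spread the law of $(z_n+\hat y)/n$ uniformly over the cells on which $u_n$ is constant. By (4), the resulting densities are bounded. They converge weakly to the uniform law on $y_0+\delta B$. Along the sequence from Step 2, it follows that
$$n^{-1}\mathbf Ev_n(z_n+\hat y)\to\bar u(y_0).$$
So (5) at $z=0$ gives $\bar u(0)\le\eta$.

In (U), $-v_n$ is also admissible, and (5) at $\lfloor nx\rfloor$ gives $\bar u(x)\ge\zeta-\eta$. In (D), $u(y)=\zeta-M(y_d-1)$ a.e. on $\{y_d\ge1\}$, so the choice of $\delta$ gives $\bar u\ge\zeta-\eta$ on $Y$. ∎

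In (D), the restriction of $\bar u$ to $K$ is a test function, so $I(\zeta-2\eta)\le J+\eta$. In (U), we still have to obtain compact support.

**Lemma 12.** *Consider (U), and let $0<\zeta_0<\zeta_*$ and $H<\infty$. Suppose that for every large $R$ there is a Lipschitz function $u$ on $U_R$ with $u(x)-u(0)\ge\zeta_0$ and $\int_{U_R}\sigma(\nabla u)\le H$. Then $I(\zeta_0)\le H$.*

*Proof.* Since $\sigma(0)=0$, we may add a constant to $u$ and truncate it, so that $0=u(0)\le u\le u(x)=\zeta_0$. Let $\phi(t)=\sup_{|p|\le t}\sigma(p)$.

*Case 1: $\liminf_{t\to0}\phi(t)/t^d=0$.* Let $\chi$ take values in $[0,1]$, equal $1$ on $U_{R/2}$, vanish off $U_R$, and satisfy $|\nabla\chi|\le2/R$. For $\theta\in(0,1)$, convexity gives
$$\sigma(\nabla(\theta\chi u))\le\theta\sigma(\chi\nabla u)+(1-\theta)\sigma\Big(\frac{\theta u\nabla\chi}{1-\theta}\Big)\le\sigma(\nabla u)+\phi(C_\theta/R).$$
So $I(\theta\zeta_0)\le H+CR^d\phi(C_\theta/R)$. Let $R\to\infty$ along a sequence on which the last term tends to zero, and then let $\theta\to1$.

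*Case 2: $\phi(t)\ge ct^d$ for small $t$.* By symmetry and convexity, $\sigma(|p|_\infty e_1)\le\sigma(p)\le\sigma(|p|_1e_1)$. Hence $\sigma(p)\ge\phi(|p|/d)$, and so $\sigma(p)\ge c|p|^d$ for small $p$.

The same bound holds for large $p$, by Lemma 3(c) and Lemma 8 with $\lambda$ a small multiple of $|p|^{d-1}$. By monotonicity along rays, it holds for all $p$. Thus $\int_{U_R}|\nabla u|^d\le CH$.

Morrey's inequality on a $(d-1)$-dimensional sphere gives, for a.e. $r<R$,
$$\big(\operatorname{osc}_{\partial U_r}u\big)^d\le Cr\int_{\partial U_r}|\nabla u|^d .$$
Integrate this against $dr/r$ over $(2|x|,R)$. We find $r$ in this interval such that the range $[t_1,t_2]$ of $u$ on $\partial U_r$ satisfies $(t_2-t_1)^d\le CH/\log(R/(2|x|))$.

Define $w=(u-t_2)^+-(t_1-u)^+$ on $U_r$, and $w=0$ elsewhere. Then $w$ is Lipschitz with compact support, $\int\sigma(\nabla w)\le H$, and $w(x)-w(0)\ge\zeta_0-(t_2-t_1)$. Let $R\to\infty$ and use the continuity of $I$. ∎

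In both models we now have $I(\zeta-2\eta)\le J+\eta$ for all small $\eta$. Hence $I(\zeta)\le J$. Together with Corollary 7, this proves the limit in Theorem 1.

## 5. Positivity of the rate

The following lemma is also used for Theorem 2.

**Lemma 13.** *Suppose that $\Lambda(1)<\infty$ and $\mu>-\infty$, and let $\varepsilon>0$. The following holds for all sufficiently small $\delta>0$.*

*Let $\pi_n$ be a random path from $0$, independent of the weights, with at most $\delta n$ steps. Suppose its endpoint $Z$ satisfies $\max_z\mathbf P(Z=z)=O(n^{-d})$. Let $F_n=\mathbf E\sum_{e\in\pi_n}\tau_e^+$. In (U), let $F_n'$ be the same quantity for $\lfloor nx\rfloor+\pi_n$. In (D), let $F_n'=0$. Then for some $c>0$ and all large $n$,*
$$P\big(T_n>(\mu+\varepsilon)n+F_n+F_n'\big)\le e^{-cn^d}.$$

*Proof.* For even $k$, let $y=\lfloor kx\rfloor$ in (U) and $y=ke_d$ in (D). We claim that for all large even $k$,
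$$ET(0,y)<(\mu+\varepsilon/4)k. \tag{10}$$
In (U), this follows from the definition of $\mu$.

In (D), fix an integer $l\ge1$ and $\theta\in(0,1)$. Concatenate $\lfloor(1-\theta)k/l\rfloor$ successive optimal $l$-step paths, breaking ties uniformly at random. The weights and displacements of the pieces are i.i.d. By symmetry, the transversal displacements have mean zero. So with probability tending to one, we can continue to $ke_d$ along a path chosen without looking at the later weights. Thus, with probability tending to one,
$$T(0,y)/k\le(1-\theta)ET_l/l+\theta E\tau^++o(1).$$
The variables $T(0,y)^+/k$ are uniformly integrable. Taking $l$ large and $\theta$ small gives (10).

Let $T^\ell$ denote the passage time over self-avoiding paths with at most $\ell$ steps. Given $k$, choose $\ell$ so that (10) holds for $T^\ell$. Consider the following list of moves.

* In (U): $\lfloor n/k\rfloor$ copies of $y$, followed by at most $dn/k+O(1)$ single steps, with total displacement $\lfloor nx\rfloor$.
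* In (D): $\lfloor(1-\delta)n/k\rfloor$ copies of $y$, followed by $\lceil\delta n\rceil+k$ single steps.

Make these moves starting from $z$. Let $H(z)$ be the sum of $T^\ell$ over the $y$-moves and of $\tau^+$ over the single steps. If $k$ is large and $\delta$ is small, then $EH(z)\le(\mu+\varepsilon/2)n$ for large $n$.

Now follow $\pi_n$ and then make these moves. In (U), finish by traversing $\lfloor nx\rfloor+\pi_n$ backwards. In (D), stop on reaching level $n$. Averaging over $\pi_n$ gives
$$T_n\le F_n+F_n'+\mathbf EH(Z).$$

We can write $\mathbf EH(Z)=\sum_i\omega_iX_i$, where each $X_i$ is of the form $T^\ell(z,z+y)$ or $\tau_e^+$. The coefficients satisfy $0\le\omega_i\le Cn^{1-d}$ and $\sum\omega_i\le Cn$. The $X_i$ split into a bounded number of classes, each consisting of independent variables. Also $\log Ee^{t(X_i-EX_i)}=o(t)$ as $t\downarrow0$, uniformly in $i$. For a small fixed $\lambda>0$, Hölder's inequality therefore gives
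$$\log E\exp\Big(\lambda n^{d-1}\sum_i\omega_i(X_i-EX_i)\Big)\le\lambda\varepsilon n^d/4 .$$
So $P(\mathbf EH(Z)>(\mu+\varepsilon)n)\le e^{-\lambda\varepsilon n^d/4}$. ∎

**End of the proof of Theorem 1.** Assume (C). By Lemma 8, $\Lambda$ is finite, so $E\tau^+<\infty$. If $\zeta<\mu$, then $P(T_n\ge\zeta n)\to1$ and $I(\zeta)=0$. The case $\zeta=\mu<\zeta_*$ follows by continuity.

Let $\zeta>\mu$. If $\mu=-\infty$, replace $\tau$ by $\max(\tau,-M)$. This increases $T_n$. Since $\mu=\inf ET_n/n$, the new time constant is finite and less than $\zeta$ for large $M$. So we may assume $\mu>-\infty$.

Take $\varepsilon=(\zeta-\mu)/4$ and $\pi_n=\gamma_y$, with $y$ uniform in $\delta'nB$ and $\delta'$ small. Lemmas 9 and 13 give $P(T_n\ge\zeta n)\le e^{-cn^d}$ for large $n$. Hence $I(\zeta)>0$. ∎

## 6. Proof of Theorem 2

Let $g=f^{-1/(d-1)}$, which is nonincreasing. We use radii of the form $R=\alpha n/G(n)$, with $\alpha>0$ fixed. Since $G(n)\le g(1)\log n$ and $G(n)\to\infty$, we have $R\to\infty$ and $R=o(n)$. Also $G(n)-G(R)=O(\log G(n))$, so $G(R)\sim G(n)$.

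For $\theta\in(0,1]$, comparison with an integral gives
$$\log2\sum_{k:\,1\le2^k\le R}g\big((R2^{-k})^\theta\big)\le G(R)/\theta+C. \tag{11}$$
Polar coordinates give
$$\varrho\int_{\mathcal C\cap\{1\le N<2\}}N^{-d}=\varrho\int_{\mathcal C\cap\{1\le|y|<2\}}N^{-d}=\kappa\log2. \tag{12}$$

### 6.1 Lower bound on the probability

Fix $\varepsilon>0$. Let $R=(\xi+2\varepsilon)n/(\nu G(n))$ and $M=4\max(1,g(1))$. Put $\psi(r)=0$ for $r\le1$, and
$$\psi(r)=R\int_1^{\min(r,R)}g(MR/t)\,\frac{dt}t\qquad\text{for }r\ge1.$$
Then $\nu\psi(R)=\nu R(G(MR)-G(M))\sim(\xi+2\varepsilon)n$.

Let $\mathcal E$ be the event that, for all $z\in\mathbb L\cap\mathcal C$ with $N(z)<R$ and all $s\in S$,
$$\tau_{(z,z+s)}\ge t_{z,s}:=\big(\psi(N(z+s))-\psi(N(z))\big)^+ .$$
By Harris' inequality, $-\log P(\mathcal E)\le\sum_{z,s}h(t_{z,s})$.

Put $\Delta_s(z)=(N(z+s)-N(z))^+$, so that $\Delta_s(z)\le N(s)\le1$. Suppose $2^k\le N(z)<2^{k+1}$ with $k\ge0$, and write $b_k=MR2^{-k-2}\ge R2^{-k}$. Then
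$$t_{z,s}\le Rg(b_k)\Delta_s(z)/N(z)\le b_k .$$
For $0\le t\le b_k$ we have $h(t)\le(1+\varepsilon)t^df(b_k)+C$. Since $g^df=g$,
$$h(t_{z,s})\le(1+\varepsilon)R^dg(R2^{-k})\,\Delta_s(z)^dN(z)^{-d}+C .$$
The finitely many $z$ with $N(z)<1$ have $t_{z,s}\le Rg(b_0)\le b_0$, so they contribute $O(R^d)$.

Let $y$ be an interior point of $\mathcal C$ at which $N$ is differentiable. By subadditivity of $N$, we have $\sum_sa_s\,s\cdot\nabla N(y)\le|a|_q$ for all $a\ge0$. By duality, $\sum_s((s\cdot\nabla N(y))^+)^d\le1$.

If $2^{-k}z\to y$, then convexity and homogeneity give $\Delta_s(z)\to(s\cdot\nabla N(y))^+$. By dominated convergence and (12),
$$\limsup_{k\to\infty}\sum_{z:\,2^k\le N(z)<2^{k+1}}N(z)^{-d}\sum_s\Delta_s(z)^d\le\kappa\log2 .$$
Combining this with (11), we obtain
$$-\log P(\mathcal E)\le(1+\varepsilon+o(1))\,\kappa R^dG(n).$$

Let $\partial=\{z\in\mathbb L\cap\mathcal C:R\le N(z)<R+1\}$. Let $T_n'$ be the least passage time from $\partial$ to $\lfloor nx\rfloor+\partial$ in (U), and from $\partial$ to level $n$ in (D). Every point of $\partial$ is reached from $0$ in $O(R)=o(n)$ steps. Chernoff's bound and a union bound show that $T_n\le T_n'+\varepsilon n/2$ with probability tending to one. So the increasing event $\{T_n'\ge(\mu-\varepsilon)n\}$ has probability tending to one.

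Intersect this event with $\mathcal E$, and in (U) also with the translate of $\mathcal E$ by $\lfloor nx\rfloor$. On $\mathcal E$, a path from $0$ has weight at least $\psi(R)$ when it first hits $\partial$. So on the intersection, for large $n$,
$$T_n\ge\nu\psi(R)+(\mu-\varepsilon)n\ge(\mu+\xi)n .$$
By Harris' inequality,
$$-\log P(T_n\ge(\mu+\xi)n)\le(1+\varepsilon+o(1))\,\nu^{1-d}\kappa(\xi+2\varepsilon)^d\frac{n^d}{G(n)^{d-1}} .$$
Since $\varepsilon$ is arbitrary, this proves one half of Theorem 2.

### 6.2 A random path of nearly minimal energy

Fix $\varepsilon\in(0,1)$ and a lattice cube $Q\subset\mathcal C$ of large side $L$. Choose $z_0$ uniformly in $Q$ and, independently, $y$ uniformly in $mB$, where $m=\delta n$. Let $\pi_n$ follow a fixed path from $0$ to $z_0$, and then $z_0+\gamma_y$. For small $\delta$, Lemma 13 applies to $\pi_n$.

Let $\omega_e$ be the expected number of traversals of $e$ by $\pi_n$, so that $F_n=\sum_e\omega_e\tau_e^+$. By (4),
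$$\omega_e\le C_L(1+|e|)^{1-d},\qquad\sum_e\omega_e\le C\delta n+C_L, \tag{13}$$
with constants that do not depend on $\delta$.

We claim that if $L$ is large, there is $k_0$, independent of $m$, such that
$$\sum_{2^k\le|e|<2^{k+1}}\omega_e^q\le(1+\varepsilon)\kappa^{1-q}\log2\qquad\text{for }k\ge k_0. \tag{14}$$

Let $|z|$ be large in terms of $L$. The probability $\omega(z,s)$ that $\pi_n$ steps from $z$ to $z+s$ is $1/\#Q$ times the expected number of $s$-steps of $\gamma_y$ that start in $z-Q$. These steps occur at times spaced by $1/a_s(y)$. The times lie in the interval $\mathcal I=\{t\in[0,1]:ty\in W_z\}$, where $W_z=z+W_0$ is a real cube of side $L+C$ around $z-Q$. So their number is at most $a_s(y)|\mathcal I|+\mathbf 1\{\mathcal I\ne\emptyset\}$.

By (4), $\mathbf P(\mathcal I\neq\emptyset)\le CL^{d-1}|z|^{1-d}$. Put $\Phi_s=a_sN^{-d}\mathbf 1_{\mathcal C}$. The substitution $w=ty$ gives
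$$\mathbf E\big[a_s(y)|\mathcal I|\big]\le\frac1{m^d|B|}\int_{W_z\cap\mathcal C}a_s(w)\int_{N(w)/m}^\infty t^{-d-1}dt\,dw=\frac1{d|B|}\int_{W_z}\Phi_s .$$
Since $\#Q=\varrho L^d(1+O(1/L))$, we get
$$\omega(z,s)\le\frac1{\kappa|W_z|}\int_{W_z}\Phi_s+\frac CL|z|^{1-d},$$
where $C$ does not depend on $L$.

Now $\sum_s\Phi_s^q=N^{-d}\mathbf 1_{\mathcal C}$. Jensen's inequality, Minkowski's inequality and (12) give, as $k\to\infty$,
$$\Big(\sum_{2^k\le|z|<2^{k+1}}\sum_s\omega(z,s)^q\Big)^{1/q}\le(\kappa^{1-q}\log2)^{1/q}+C/L+o(1).$$

In (U), an edge can be used in both orientations only if it lies within distance $C_L$ of a coordinate hyperplane. There are $O(2^{k(d-1)})$ such edges in the $k$th shell, and $O(2^{k(d-1)})$ edges near the boundary of the shell. By (13), they contribute $o(1)$. This proves (14).

### 6.3 Upper bound on the probability

Let $c_d=\sup_{t\ge0}(t-t^d)$. For $H>0$, the functions $H^{1-d}t^d$ and $Hc_d\lambda^q$ on $[0,\infty)$ are Legendre conjugate.

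Split the supremum defining $h^*$ at $\max(t_0,C_\varepsilon)$, and use (3) with $\theta$ close to $1$. This gives, for all $\lambda\ge0$ and $t_0\ge1$,
$$\Lambda(\lambda)\le(1+\varepsilon)c_d\,g(t_0)\lambda^q+C_\varepsilon(1+\lambda t_0). \tag{15}$$

Let $R=\alpha n/G(n)$. We bound $\log Ee^{R^{d-1}F_n}=\sum_e\Lambda(R^{d-1}\omega_e)$ in three ranges.

* The edges with $|e|<2^{k_0}$ contribute $O(R^d)$, by (15) with $t_0=1$.
* On the shell $2^k\le|e|<2^{k+1}$, with $k\ge k_0$ and $2^k\le R$, use (15) with $t_0=(R2^{-k})^{1-\varepsilon}$. By (13), the error terms on this shell sum to $O(R^d(2^k/R)^\varepsilon)$, so their total over $k$ is $O(R^d)$. By (14) and (11), the main terms total at most $\frac{(1+\varepsilon)^2}{1-\varepsilon}c_d\kappa^{1-q}R^dG(n)+O(R^d)$.
* The remaining edges have $|e|>R$, so $R^{d-1}\omega_e\le C_L$. By convexity, $\Lambda(\lambda)\le C_L'\lambda$ on $[0,C_L]$. By (13), these edges contribute at most $\varepsilon nR^{d-1}/2$, provided $\delta$ is small enough in terms of $L$ and $\varepsilon$.

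For small $\delta$, the variables $F_n$ and $F_n'$ are independent. Lemma 13 and Markov's inequality give
$$P(T_n\ge(\mu+\xi)n)\le e^{-cn^d}+\exp\Big(-(\xi-2\varepsilon)nR^{d-1}+\nu\tfrac{(1+\varepsilon)^2}{1-\varepsilon}c_d\kappa^{1-q}R^dG(n)+O(R^d)\Big).$$
Since $G(n)\to\infty$, both $e^{-cn^d}$ and the $O(R^d)$ term are negligible at speed $n^d/G(n)^{d-1}$. Let $\varepsilon\to0$ and optimize over $\lambda=\alpha^{d-1}$:
$$\liminf_n-\frac{G(n)^{d-1}}{n^d}\log P(T_n\ge(\mu+\xi)n)\ge\sup_{\lambda>0}\big(\lambda\xi-\nu\kappa^{1-q}c_d\lambda^q\big)=\nu^{1-d}\kappa\,\xi^d .$$
Together with Section 6.1, this proves Theorem 2. ∎
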